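\documentclass{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsfonts, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dm}{\,\mathrm{d}\mathfrak m}
\newcommand{\vv}{\langle v \rangle}
\newcommand{\xx}{\langle \xi \rangle}
\newcommand{\bu}{\mathbf u}
\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathcal P}
\newcommand{\EE}{\mathcal E}
\newcommand{\DD}{\mathcal D}
\newcommand{\KK}{\mathcal K}
\DeclareMathOperator{\dv}{div}

\title[Blow-up for the non-cutoff Boltzmann equation]{Blow-up for the non-cutoff Boltzmann equation from data uniformly near a Maxwellian}
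\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth solutions of the three-dimensional Boltzmann equation without cutoff whose mass and energy densities become infinite in finite time. The collision kernel is the standard one, with $\gamma>\sqrt3$ and $\gamma+2s\le 2$. If the period is large, the initial data can be taken arbitrarily close to a Maxwellian in a weighted $L^\infty$ norm. The proof combines a new solution of the Euler equations, in which a weak sound wave focuses into an implosion without forming a shock, with a hydrodynamic limit that holds up to the singular time. For the hard potentials given by inverse power laws, the same argument shows that arbitrarily small perturbations produce arbitrarily large densities.
\end{abstract}
\maketitle

\section{Introduction}

This paper is about singularities of the Boltzmann equation
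\begin{equation}\label{e:boltzmann}
f_t+v\cdot\nabla_x f=Q(f,f),
\end{equation}
where $f(t,x,v)\ge0$, $v\in\R^3$, and $x$ lies in the torus $\T^3_L=(\R/L\mathbb Z)^3$. The collision operator is
\[ Q(g,h)(v)=\int_{\R^3}\int_{\mathbb S^2}B\,[g(v_*')h(v')-g(v_*)h(v)]\dd\sigma\dd v_*,\qquad v',v_*'=\frac{v+v_*}2\pm\frac{|v-v_*|}2\sigma .\]
With $\theta$ the angle between $v-v_*$ and $\sigma$, we take the non-cutoff kernel in its symmetrized form
\[ B=|v-v_*|^\gamma b(\cos\theta),\qquad b(\cos\theta)\approx\theta^{-2-2s}\ \text{ for }\theta\le\pi/2,\qquad b(\cos\theta)=0\ \text{ for }\theta>\pi/2 .\]
Throughout the paper,
\begin{equation}\label{e:range}
\gamma>0,\qquad 0<s<1/2,\qquad \gamma+2s\le2 .
\end{equation}
Let $\mathcal S$ be the space of functions of $(x,v)$ all of whose derivatives decay faster than any power of $|v|$. A \emph{smooth solution} is a nonnegative solution that is $C^\infty$ in time with values in $\mathcal S$. We write $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\vv=(1+|v|^2)^{1/2}$.

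Silvestre and Snelson \cite{SS} proved that, on a fixed torus, data with $|f_0-M|<\eps_1\vv^{-q}$ give rise to global smooth solutions, if $q$ is large and $\eps_1$ is small. Their proof rests on the theorem of Imbert and Silvestre \cite{IS} that a solution stays smooth while
\begin{equation}\label{e:hydro}
0<m_0\le\int_{\R^3} f\dd v\le M_0,\qquad \int_{\R^3}|v|^2f\dd v\le E_0,\qquad \int_{\R^3} f\log f\dd v\le H_0
\end{equation}
at every $(t,x)$. Both papers suggest, by analogy with compressible fluids, that \eqref{e:hydro} should fail for some solutions. We prove that it does. On a large torus, it even fails for data as close to $M$ as we please.

\begin{thm}\label{t:main}
Assume $\gamma>\sqrt3$ and $\gamma+2s\le2$. There is $r\in(1,3-\sqrt3)$ with the following property. Given any $\eps_0>0$, for every sufficiently large $L$ there is a local Maxwellian $f_0\in\mathcal S$ on $\T^3_L\times\R^3$ with
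\begin{equation}\label{e:small}
|f_0(x,v)-M(v)|<\eps_0\,e^{-|v|^2/4},
\end{equation}
such that the unique smooth solution of \eqref{e:boltzmann} with initial data $f_0$ blows up at a finite time $T_*$. More precisely, there are $c_1,c_2>0$ such that, as $t\uparrow T_*$,
\[ (T_*-t)^{3(1-1/r)}\int_{\R^3}f(t,0,v)\dd v\to c_1,\qquad (T_*-t)^{5(1-1/r)}\int_{\R^3}|v|^2f(t,0,v)\dd v\to c_2 .\]
\end{thm}

The function $Lf(Lt,Lx,v)$ solves \eqref{e:boltzmann} on the unit torus. Thus the smallness assumption in \cite[Theorem 1.1]{SS} cannot be removed.

\begin{cor}
If $\gamma>\sqrt3$ and $\gamma+2s\le2$, then on every torus there is a strictly positive $f_0\in\mathcal S$ for which \eqref{e:boltzmann} has no global smooth solution.
\end{cor}

The second theorem covers the whole range \eqref{e:range}. This includes all the hard potentials coming from inverse power laws, for which $\gamma=1-4s>0$.

\begin{thm}\label{t:main2}
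Assume \eqref{e:range}. Given $\eps_0>0$ and $K>0$, for every sufficiently large $L$ there is a smooth solution of \eqref{e:boltzmann} on $[0,t_1]\times\T^3_L\times\R^3$, for some $t_1>0$, whose initial data satisfies \eqref{e:small} and such that $\int f(t_1,0,v)\dd v>K$.
\end{thm}

Global solutions near $M$ were first obtained without cutoff in \cite{GS,AMUXY}. Perturbations with polynomial decay are treated in Sobolev spaces in \cite{AMSY}, and in $L^\infty$ in \cite{AMSY2,SS}. Theorem \ref{t:main2} shows that $L^\infty$ stability cannot be uniform in the period.

Smooth implosions of the compressible Euler equations were discovered by Merle, Rapha\"el, Rodnianski and Szeftel \cite{MRRS}. The profiles for a monatomic gas that we use are due to Shao, Wang, Wei and Zhang \cite{SWWZ}. Bedrossian, Chen, Gualdani, Ji, Vicol and Yang \cite{BCGJVY} lifted them to singular solutions of the Landau equation for $\gamma\in(\sqrt3,2]$. Jiang, Shao, Wei, Zhang and Zhou \cite{JSWZZ} did the same for the Boltzmann equation with the cutoff kernel $|v-v_*|^\gamma/4\pi$. The idea of lifting an implosion, and the threshold $\sqrt3$, come from these works.

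Theorem \ref{t:main} goes beyond them in two ways. To our knowledge, it is the first blow-up result for the inhomogeneous Boltzmann equation without cutoff, and it falls inside the range of the conditional regularity theory. Also, the data in \cite{BCGJVY,JSWZZ} are perturbations of a truncated imploding profile, so the collapse is already under way at the initial time. Here it develops out of a gas that is almost uniform and almost at rest. This seems to be new for the Euler equations as well (Proposition \ref{p:euler}).

\begin{remark}
The $x$-derivatives of $f_0$ of order $j\ge1$ are $O(L^{-j})$, so $f_0-M$ can be made small in any polynomially weighted $C^k$ norm. It is spread over a large region, and it is not small in $L^2$.
\end{remark}

\subsection{Strategy for the proof}

On a large torus, the gas follows the Euler equations. A converging spherical sound wave gains amplitude as it approaches the center. We must shape it so that it turns exactly into the implosion of \cite{SWWZ}, with no shock anywhere. To do this, we prescribe the sound speed at the center for all times and solve the equations outward, using the enclosed mass as the evolution variable. In that direction the linearized equations have a maximum principle. Applied to the generators of the symmetries of the equations, it gives global gradient bounds.

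Exchanging the roles of time and space is a familiar device in control theory \cite{Li}. Invariant regions for related gradient variables were found in \cite{CEHS} for supersonic expanding waves, and global smooth radial flows of small amplitude are constructed in \cite{ASY}.

When $\gamma>\sqrt3$, the local Knudsen number $\kappa$ of the implosion tends to zero at the singularity. We then expect a solution of \eqref{e:boltzmann} to stay near the corresponding local Maxwellian. A Gaussian weight is adapted to the collision operator, but the transport term makes it lose three powers of $|v|$. We use the weight $(M+\kappa^2\vv^{-2p})^{-1}$ instead. A weight that is Gaussian on a ball of logarithmic size and polynomial outside was introduced, in the cutoff case, in \cite{JSWZZ}. The algebraic form of ours splits each function into a Gaussian part and a polynomial part, in the spirit of \cite{Caflisch,GMM}. This reduces the non-cutoff estimates to classical ones, up to harmless powers of $\log\kappa$.

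Finally, the implosion has finitely many unstable directions. As in \cite{MRRS}, we remove them by adjusting the initial data with Brouwer's theorem. Conditional regularity guarantees that the solution exists for as long as our estimates hold.

\subsection{Further comments on the range of parameters}

We do not prove blow-up for inverse power laws. The condition $\gamma>\sqrt3$ is what makes $\kappa$ decay along the profiles of \cite{SWWZ}. For $\gamma<\sqrt3$, Golding, Henderson and Silvestre \cite{GHS} showed that these profiles cannot be lifted. The condition $\gamma+2s\le2$ comes from \cite{IS}. In Theorem \ref{t:main} it forces $s<1/2$, which shortens several estimates.

\subsection{Notation}

For functions of $v$, we set
\[ (g,h)_p=\int\vv^{2p}gh\dd v,\qquad \|h\|_p=(h,h)_p^{1/2},\qquad \|h\|_{p,*}=\|\vv^{p+\gamma/2}h\|_{H^s},\qquad \|h\|_G=\|M^{-1/2}h\|_{L^2}.\]
A function is \emph{microscopic} if it is orthogonal in $L^2$ to $1$, $v$ and $|v|^2$. Multiplication by a bounded Lipschitz function is bounded on $H^s$, and we use this fact freely.

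\section{Preliminaries}

\subsection{Conditional regularity}

\begin{thm}[{\cite[Theorem 1.2]{IS}}]\label{t:reg}
Let $\gamma>0$ and $\gamma+2s\le2$. A periodic smooth solution on $[0,T)$ that satisfies \eqref{e:hydro} is bounded in $\mathcal S$ on $[t_0,T)$, for each $t_0>0$.
\end{thm}

\subsection{Self-similar implosions}

The velocity $\bu$ and the sound speed $c$ of an isentropic monatomic gas satisfy
\begin{equation}\label{e:euler}
c_t+\bu\cdot\nabla c+\tfrac13c\dv\bu=0,\qquad \bu_t+\bu\cdot\nabla\bu+3c\nabla c=0 .
\end{equation}
We place the singularity at $(t,x)=(0,0)$, and write $\tau=-t$ and $\nu=1/r$.

\begin{thm}[{\cite[Theorems 1.1 and 2.1]{SWWZ}}]\label{t:profile}
There are exponents $r\in(5/4,3-\sqrt3)$, arbitrarily close to $3-\sqrt3$, for which \eqref{e:euler} has a smooth solution on $\{t<0\}\times\R^3$ of the form
\[ \bu=-\tau^{\nu-1}\bar u(y)\frac x{|x|},\qquad c=\tau^{\nu-1}\bar c(y),\qquad y=\frac{|x|}{\tau^\nu},\]
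with the properties
\begin{gather}
\bar c\gtrsim\langle y\rangle^{1-r},\qquad |\bar u^{(j)}|+|\bar c^{(j)}|\lesssim_j\langle y\rangle^{1-r-j}\quad(j\ge0),\label{e:decay}\\
\sup_{y>0}\big(\max(\bar u',\bar u/y)+|\bar c'|\big)<\nu,\label{e:repulsive}\\
y\bar u>4\bar c^{\,2}\quad\text{wherever }\ \bar u+\bar c<\nu y .\label{e:exterior}
\end{gather}
\end{thm}

In the notation of \cite{SWWZ}, $\bar u=-U_E/r$ and $\bar c=S_E/(3r)$. Inequality \eqref{e:exterior} follows from the last item of their Theorem 2.1, in which the constant $a(1+a)$ tends to $3+\sqrt3$. One step of their proof is computer assisted. By \eqref{e:decay} and \eqref{e:euler}, the solution extends smoothly to $t=0$, $x\ne0$, where it is homogeneous of degree $1-r$.

\subsection{Coercivity and trilinear estimates}

Let $\mathcal U_K$ be the set of functions $F(v)\ge0$ with $\int F\ge1/K$ and $\|F\|_6\le K$. The following is contained in \cite[Theorems 1.1 and 1.2]{He}.

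\begin{prop}\label{p:He}
We have $|(Q(g,h),\phi)_0|\lesssim\|g\|_6\|h\|_{2s,*}\|\phi\|_{0,*}$. If $F\in\mathcal U_K$, then
\[ (Q(F,h),h)_0\le-c_K\|h\|_{0,*}^2+C_K\|h\|_{\gamma/2}^2 .\]
\end{prop}

Let $\|h\|_{G,*}$ be the $N^{s,\gamma}$ norm of $M^{-1/2}h$, as defined in \cite{GS}. Let $P$ be the projection onto the span of $M$, $vM$, $|v|^2M$ that is orthogonal for $\|\cdot\|_G$. We only need the following facts, from \cite[Section 2 and Theorem 8.1]{GS}.

\begin{prop}\label{p:GS}
We have $\|M^{-1/2}h\|_{0,*}\lesssim\|h\|_{G,*}\lesssim\|M^{-1/2}h\|_{s,*}$, and
\[ \Big|\int Q(g,h)\frac\phi M\dd v\Big|\lesssim\|g\|_G\|h\|_{G,*}\|\phi\|_{G,*},\qquad \int\big(Q(M,h)+Q(h,M)\big)\frac hM\dd v\le-c\|h-Ph\|_{G,*}^2 .\]
\end{prop}

Estimates like the next ones are known for $\gamma\le1$ (see \cite{AMSY}). We give the proof in our range.

\begin{lemma}\label{l:poly}
For $p\ge8$,
\begin{equation}\label{e:P1}
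|(Q(g,h),\phi)_p|\le C_p\big(\|g\|_6\|h\|_{p+1,*}+\|g\|_{p,*}\|h\|_6\big)\|\phi\|_{p,*}.
\end{equation}
There is $p_0(K)\ge 8$ such that, if $p\ge p_0(K)$, $F\in\mathcal U_K$ and $\|\tilde F\|_6\le K$, then $(Q(F,F),F)_p\le C\|F\|_p^2$ and
\begin{equation}\label{e:P2}
(Q(F,h)+Q(h,\tilde F),h)_p\le-c\|h\|_{p,*}^2+C\|h\|_p^2+C\big(\|F\|_{p,*}^2+\|\tilde F\|_{p+1,*}^2\big)\|h\|_6^2 .
\end{equation}
Here $c>0$ and $C$ depend on $p$ and $K$.
\end{lemma}

\begin{proof}
Let $m=\vv^p$, $H=mh$ and $\Phi=m\phi$. With integrals taken in $\sigma$, $v_*$ and $v$,
\[ (Q(g,h),\phi)_p=\int Bg_*H\big(\Phi'\cos^p\tfrac\theta2-\Phi\big)+\int Bg_*h\big(m'-m\cos^p\tfrac\theta2\big)\Phi'=:I+II .\]
We have $\langle v'\rangle^2=\vv^2\cos^2\frac\theta2+\langle v_*\rangle^2\sin^2\frac\theta2+e\sin\theta$ with $|e|\le|v\times v_*|$. Hence $|\langle v'\rangle-\vv\cos\frac\theta2|\le\langle v_*\rangle\sin\frac\theta2$, and
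\[ |m'-m\cos^p\tfrac\theta2|\le m_*\sin^p\tfrac\theta2+C_p\theta^{p-1}\vv\langle v_*\rangle^{p-1}+C_p\theta\vv^{p-1}\langle v_*\rangle .\]
We apply Cauchy--Schwarz to each of the three resulting terms. In the first two we use the change of variables $v_*\mapsto v'$, which produces a factor $\sin^{-3-\gamma}\frac\theta2$. In the third we use $v\mapsto v'$, which produces $\cos^{-3-\gamma}\frac\theta2$ (see \cite{ADVW}). The result is
\[ |II|\le\big(o_p\|h\|_6\|g\|_{p+\gamma/2}+C_p\|h\|_6\|g\|_p+C_p\|g\|_6\|h\|_p\big)\|\phi\|_{p+\gamma/2},\]
where $o_p=C\int b\sin^{p-3}\frac\theta2\dd\sigma\to0$ as $p\to\infty$. In the same way,
\[ |I-(Q(g,H),\Phi)_0|\le C_p\|g\|_6\|h\|_{p+\gamma/2}\|\phi\|_{p+\gamma/2}.\]
Proposition \ref{p:He} now gives \eqref{e:P1}.

When $g=F$ and $\phi=h$, it also gives $I\le-c_K\|h\|_{p,*}^2+C\|h\|^2_{p+\gamma/2}$. On the other hand, the cancellation lemma \cite{ADVW} yields
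\[ I\le\frac12\int BF_*\big(H'^2\cos^{2p}\tfrac\theta2-H^2\big)=-\frac12\int BF_*H^2\big(1-\cos^{2p-3-\gamma}\tfrac\theta2\big)\le-2c_0\|h\|_{p+\gamma/2}^2,\]
with $c_0>0$ depending on $K$ but not on $p$. A convex combination of these two bounds gives $I\le-c_0\|h\|^2_{p+\gamma/2}-c\|h\|_{p,*}^2$. If $o_pK\le c_0$, the first term absorbs the $o_p$ part of $II$ for $(Q(h,\tilde F),h)_p$, and likewise for $(Q(F,F),F)_p$. Young's inequality takes care of the other terms.
\end{proof}

\subsection{Short-time existence}

Local solutions for hard potentials are constructed in \cite{HJ,LLX}. We need a version in the class $\mathcal S$.

\begin{prop}\label{p:local}
Let $0\le f_0\in\mathcal S$ have positive mass density. There is a smooth solution with positive mass density on a maximal interval $[0,T_*)$, and any smooth solution with the same data agrees with it there. If $T_*<\infty$, then \eqref{e:hydro} fails on $[0,T_*)$. If $0\le f_0^n\to f_0$ in $\mathcal S$ and $t_1<T_*$, then the corresponding solutions exist on $[0,t_1]$ for large $n$ and converge in $C([0,t_1];\mathcal S)$.
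\end{prop}

\begin{proof}
The difference $h=f-\tilde f$ of two solutions satisfies $h_t+v\cdot\nabla_xh=Q(f,h)+Q(h,\tilde f)$. So \eqref{e:P2} and Gr\"onwall's lemma give uniqueness.

For existence, we add $\eta(\Delta_{x,v}-\vv^8)f$ to the right-hand side of \eqref{e:boltzmann}. Because of \eqref{e:P1} and
\begin{equation}\label{e:interp}
\|h\|_{p+1,*}\lesssim\|h\|_p^{1/2-s}\big(\|\nabla_vh\|_p+\|h\|_{p+4}\big)^{1/2+s},
\end{equation}
this is a semilinear parabolic equation in which $Q$ is of lower order. The contraction principle gives a local solution in $\mathcal S$. It is nonnegative. Indeed, for $h=\min(f,0)$ we have $hQ(f_+,f_+)\le0$ pointwise and $Q(f,f)-Q(f_+,f_+)=Q(f_+,h)+Q(h,f)$, so the uniqueness argument shows that $h=0$.

We need bounds independent of $\eta$. Fix $K$ with $f_0(x,\cdot)\in\mathcal U_{K/2}$ for all $x$. For $p\ge p_0(K)$, let
\[ X_{n,p}=\sum_{|\alpha|\le n}\int\|\partial_{x,v}^\alpha f\|_{p_\alpha}^2\dd x,\qquad p_\alpha=p+4(n-|\alpha|).\]
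We apply \eqref{e:P2} to $Q(f,\partial^\alpha f)+Q(\partial^\alpha f,f)$, and \eqref{e:P1} to the other terms of Leibniz's formula. While $f\in\mathcal U_K$, Lemma \ref{l:poly} gives
\[ X_{n,p}'\lesssim X_{n,p}+\sum_{|\alpha|\le n}\ \sum_{0\ne\beta\le\alpha}\int\|\partial^\beta f\|_6^2\,\|\partial^{\alpha-\beta}f\|_{p_\alpha+1,*}^2\dd x .\]
We use \eqref{e:interp}, and Sobolev's inequality in $x$ on one of the factors. For $n=8$ this gives $X_{8,p}'\lesssim(1+X_{8,p_0})X_{8,p}$. For $n>8$, it gives a linear inequality for $X_{n,p}$ with a coefficient controlled by some $X_{n-1,p'}$. A bound on $X_{8,p_0}$ also bounds $f_t$, which keeps $f$ in $\mathcal U_K$ for a short time. So all the norms $X_{n,p}$ are bounded on an interval that depends only on $K$ and $X_{8,p_0}(0)$, and we can let $\eta\to0$.

The continuation criterion follows from Theorem \ref{t:reg}. Continuous dependence follows from these bounds, compactness and uniqueness, applied on finitely many short intervals.
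\end{proof}

\section{An implosion that starts near a constant state}

\begin{prop}\label{p:euler}
Let $r$ be as in Theorem \ref{t:profile} and let $\delta>0$. There are $T>0$ and a smooth radial solution of \eqref{e:euler} on $([-T,0]\times\R^3)\setminus\{(0,0)\}$, with $c>0$, such that:
\begin{enumerate}
\item It equals the self-similar solution in a neighborhood of $(0,0)$.
\item It equals the constant state $(0,\sqrt{5/3})$ for large $|x|$.
\item At time $-T$, we have $|\bu|+|c-\sqrt{5/3}|\le\delta$ everywhere.
\end{enumerate}
\end{prop}

In this section only, $x>0$ denotes the radius and $u$ the inward radial velocity. We work in the quadrant $\tau\ge0$, $x>0$.

\subsection{Gradient variables}

The Riemann invariants $w=3c+u$ and $z=3c-u$ satisfy
\begin{equation}\label{e:riemann}
w_\tau+(u+c)w_x=-\frac{2uc}x,\qquad z_\tau+(u-c)z_x=-\frac{2uc}x .
\end{equation}
We define the functions $\mu,\alpha,\beta$ and the characteristic vector fields $E_\pm$ by
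\[ \mu=\frac uc,\qquad xw_x=u+3c\alpha,\qquad xz_x=-u+3c\beta,\qquad E_\pm=\pm\frac xc\big(\partial_\tau+(u\pm c)\partial_x\big).\]
Note that $E_-$ points toward decreasing $\tau$. Both fields increase the enclosed mass $m=\int_0^xc^3x^2\dd x$, since $E_\pm m=c^3x^3$. From \eqref{e:riemann},
\begin{equation}\label{e:identities}
\begin{gathered}
xc_x=\tfrac12c(\alpha+\beta),\qquad xu_x=u+\tfrac32c(\alpha-\beta),\\
-xw_\tau=c^2\big[3(1+\mu)(1+\alpha)-(3-\mu^2)\big],\qquad -xz_\tau=c^2\big[3\beta(\mu-1)+\mu(3-\mu)\big].
\end{gathered}
\end{equation}
The linearization of \eqref{e:riemann}, for a variation $(A,B)$ of $(w,z)$, is
\begin{equation}\label{e:linearized}
E_+A=(1+\alpha)B-(1+2\alpha+\mu)A,\qquad E_-B=(1+\beta)A-(1+2\beta-\mu)B .
\end{equation}
This system is cooperative when $\alpha,\beta\ge-1$. Time translation and the two scaling symmetries of \eqref{e:riemann} provide three solutions of it:
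\[ (-w_\tau,-z_\tau),\qquad (w-xw_x,z-xz_x)=3c(1-\alpha,1-\beta),\qquad (Xw,Xz),\quad X:=4\tau\partial_\tau+3x\partial_x+1 .\]
We have $E_+c=c(\beta-\mu)$, $E_-c=c(\alpha+\mu)$ and $E_-u=u+3c\alpha$. Together with \eqref{e:linearized} for the second solution, these give
\begin{equation}\label{e:riccati}
E_+\alpha=2(\beta-\alpha^2),\qquad E_-\beta=2(\alpha-\beta^2),\qquad E_-\mu=\alpha(3-\mu)+\mu(1-\mu).
\end{equation}
In particular, $E_-\mu\le3-\mu^2$ if $\alpha\le1$ and $\mu\le3$. Finally, $Xz-4\tau z_\tau=c(9\beta+3-4\mu)$, so
\begin{equation}\label{e:betalow}
\mu\ge0,\quad z_\tau\le0,\quad Xz\ge0\qquad\Longrightarrow\qquad\beta\ge-1/3 .
\end{equation}

\begin{lemma}\label{l:profile}
For $\tau\ge0$ and $x>0$, the self-similar solution satisfies
\[ 0<\mu<\sqrt3,\qquad|\alpha|<1,\qquad|\beta|<1,\qquad z_\tau<0,\qquad Xw>0,\qquad Xz>0 .\]
There is $y_s>0$ such that $y\to y_s$ as $\tau\to\infty$ along each $E_+$ curve, and $\alpha>0$ for $0<y\le y_s$.
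\end{lemma}

\begin{proof}
Let $\Delta_\pm=\nu y-\bar u\mp\bar c$. On functions of $y$, such as $\alpha$, $\beta$ and $\mu$, we have $E_\pm=\mp(y\Delta_\pm/\bar c)\,d/dy$. By \eqref{e:repulsive}, $\Delta_\pm'$ are bounded below by a positive constant. So $\Delta_->0$, and $\Delta_+$ changes sign once, from negative to positive, at a point $y_s$. Along an $E_+$ curve, $\tau\,dy/d\tau=-\Delta_+$, and thus $y\to y_s$.

Expanding \eqref{e:euler} at the origin gives $\bar u'(0)=1-\nu$ and $3\bar c(0)\bar c''(0)=\nu(1-\nu)$. By \eqref{e:identities}, the functions $\alpha,\beta,\mu$ are small and positive for small $y$. On $(0,y_s)$ both fields increase $y$, and \eqref{e:riccati} preserves the inequalities $0<\alpha,\beta<1$ and $0<\mu<\sqrt3$. Those for $\beta$ and $\mu$ also hold at $y_s$, because $E_-$ does not degenerate there. Since $E_+\alpha=0$ at $y_s$, we get $\alpha(y_s)=\sqrt{\beta(y_s)}\in(0,1)$.

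For $y>y_s$, the derivative $\alpha'$ has the sign of $\alpha^2-\beta$, and $\mu>0$ by \eqref{e:exterior}. As long as $\alpha\le1$, we keep $\beta<1$ and $\mu<\sqrt3$, and therefore $\alpha>-1$. If $\alpha$ reached $1$, the solution would enter the region $\alpha>\max(1,\beta)$, which is invariant as $y$ increases. There, $(w/x)_x=3c(\alpha-1)/x^2>0$. This is impossible, since $w/x$ is positive and tends to zero as $x\to\infty$.

Now consider $\tau=0$. Following the $E_-$ curves gives $\beta<1$ and $\mu<\sqrt3$. By \eqref{e:exterior}, $u>4\tau c^2/x$ for small $\tau$. If $u(0,\cdot)$ vanished, we would have $u_\tau(0,x)=3(r-1)c^2/x<4c^2/x$, a contradiction. So $\mu>0$. Also $3\alpha=-\mu-(r-1)(3+\mu)\in(-3,0)$.

Self-similarity means that $\tau\partial_\tau+\nu x\partial_x+1-\nu$ annihilates $w$ and $z$. Hence $(Xw,Xz)=3(4\nu-3)c\,(1-\alpha,1-\beta)$, which is positive since $r<4/3$. Eliminating $z_x$ from \eqref{e:riemann} gives
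\[ \big(x-r\tau(u-c)\big)z_\tau=-c^2\big[2\mu+(r-1)(1-\mu)(3-\mu)\big]<0 .\]
The factor on the left is positive because $\Delta_->0$. So $z_\tau<0$, and \eqref{e:betalow} gives $\beta>-1$.
\end{proof}

\subsection{The construction of the solution}

Let $\Gamma$ be the $E_+$ curve of the self-similar solution that starts at $(\tau,x)=(0,1)$. By Lemma \ref{l:profile}, we can fix $\tau_1$ so that $\alpha>0$ at time $\tau_1$ between the axis and $\Gamma$, including on $\Gamma$. Let $\KK$ be the region between the axis and $\Gamma$ for $0\le\tau\le\tau_1$. By scaling, we can fix $\tau_2$ so large that the $E_-$ curve from $(\tau_2,0)$ meets $\Gamma$ at a time larger than $\tau_1+1$.

Choose a smooth function $c_0(\tau)>0$ that equals $\bar c(0)\tau^{\nu-1}$ for $\tau\le\tau_2+2$, equals a constant $c_\infty$ for $\tau\ge\tau_2+3$, and satisfies
\begin{equation}\label{e:c0}
0\le-\tau c_0'\le(1-\nu)c_0 .
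\end{equation}

\medskip\noindent\textbf{Near the axis.} We look for a solution with $c(\tau,0)=c_0(\tau)$. The equations determine recursively a formal power series in $x$, even for $c$ and odd for $u$. Borel's lemma gives an approximate solution whose error vanishes to infinite order at $x=0$. Using cutoffs in $\tau$, we make it exactly self-similar for $\tau\le\tau_2+1$ and exactly constant for $\tau\ge\tau_2+4$.

Near the axis $u\pm c\ne0$, so \eqref{e:riemann} is a diagonal hyperbolic system with $x$ as the evolution variable. We solve for the correction $R$, starting from $R=0$ at $x=x'>0$. While $\|R\|_{H^2_\tau}$ is small, the usual energy estimates give
\[ \frac d{dx}\|R\|_{H^n_\tau}\le\frac{C_n}x\|R\|_{H^n_\tau}+C_{n,N}x^N\qquad\text{for all }n,N .\]
Taking $N>C_n$, we get $\|R\|_{H^n_\tau}\lesssim x^N$ for $x'\le x\le x_0$, with $x_0$ and the constants independent of $x'$. We let $x'\to0$. The limit is flat at $x=0$, and by finite speed of propagation it is supported in $\tau_2<\tau<\tau_2+5$ if $x_0$ is small. We have thus obtained a smooth radial solution in $\{m\le m_0\}$, for a small $m_0$. It is self-similar for $\tau\le\tau_2$ and constant for large $\tau$.

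\medskip\noindent\textbf{Away from the axis.} We continue with $m$ as the evolution variable and $\tau\in[0,\infty)$ as the space variable:
\begin{equation}\label{e:sideways}
w_\tau+c^4x^2w_m=-\frac{2uc}x,\qquad z_\tau-c^4x^2z_m=-\frac{2uc}x,\qquad x_m=\frac1{c^3x^2}.
\end{equation}
In this paragraph only, $\partial_\tau$ is taken at fixed $m$. The system implies $(x_\tau-u)_m=-2(x_\tau-u)/(cx)^3$. So $x_\tau=u$ is preserved, and \eqref{e:sideways} is equivalent to \eqref{e:riemann}.

Only the $E_+$ curves enter through the boundary $\tau=0$, so we need one boundary condition. We impose
\begin{equation}\label{e:bc}
xw_x=-\phi(x)(r-1)w-(1-\phi(x))\frac u4\qquad\text{at }\tau=0 .
\end{equation}
Here $\phi$ is smooth, $0\le\phi\le1$, $\phi=1$ for $x\le1$ and $\phi=0$ for $x\ge1+\eta$, with $\eta>0$ small. This is an ordinary differential equation for the boundary value of $w$. The self-similar solution satisfies it for $x\le1$, so all the compatibility conditions hold.

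Iteration along characteristics (see \cite{LY}) gives a unique smooth solution, which continues while $x$, $c$, $1/c$, $u$ and their first derivatives stay bounded. By finite speed of propagation, it is self-similar between the axis and $\Gamma$ for $\tau\le\tau_1+1$. For the same reason, on each bounded range of $m$, it equals $(0,c_\infty)$ for large $\tau$.

\subsection{Uniform gradient bounds}

\begin{lemma}\label{l:global}
If $\eta$ is small, the solution exists in the whole quadrant. It satisfies $|\alpha|<1$, $|\beta|<1$ and $0\le\mu<\sqrt3$. Outside a bounded set, $w_\tau\le0$ and $z_\tau\le0$.
\end{lemma}

\begin{proof}
Suppose that on $\{m\le m_1\}$ the solution exists and
\begin{equation}\label{e:boot}
|\alpha|\le1,\qquad|\beta|\le1,\qquad|\mu|\le2,\qquad u(0,\cdot)\ge0 .
\end{equation}
This holds for $m_1=m_0$ small, by Lemma \ref{l:profile} and because $\alpha,\beta,\mu=O(x)$ for $\tau\ge\tau_1$. Under \eqref{e:boot} we have $|xc_x|\le c$, so $1/x\lesssim c\lesssim x$ for $m\ge m_0$. Thus $x$ is bounded exactly when $m$ is. By \eqref{e:identities}, the solution is Lipschitz on each range $m_0\le m\le C$, uniformly in $\eta$. It therefore suffices to show that the inequalities in \eqref{e:boot} are strict. All sets below are intersected with $\{m\le m_1\}$.

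\medskip\noindent\textbf{Upper bounds.} By \eqref{e:bc} and \eqref{e:boot},
\begin{equation}\label{e:bc2}
-(r-1)w\le xw_x\le0\qquad\text{at }\tau=0 .
\end{equation}
So $\alpha\le0$ at $\tau=0$. On the axis, $\alpha=\beta=\mu=0$. Traced backward, every $E_+$ curve reaches $\KK$, the axis or $\tau=0$, and every $E_-$ curve reaches the axis. The inequalities $E_+\alpha\le2(1-\alpha^2)$, $E_-\beta\le2(1-\beta^2)$ and $E_-\mu\le3-\mu^2$ now give $\alpha<1$, $\beta<1$ and $\mu<\sqrt3$.

\medskip\noindent\textbf{The transition layer.} Let $\KK'$ be the union of $\KK$ and the layer swept, for $\tau\le\tau_1$, by the $E_+$ curves starting from $\{0\}\times[1,1+\eta]$. The layer has width $O(\eta)$, and the $E_-$ curves cross it transversally. By \eqref{e:riccati}, the values of $\beta$, $\mu$ and $c/x$ in the layer are within $O(\eta)$ of their values on $\Gamma$ at the same time. By \eqref{e:bc2}, we have $\alpha\ge\alpha|_\Gamma-O(\eta)$ at $\tau=0$. The equation $d\alpha/d\tau=2(c/x)(\beta-\alpha^2)$ along $E_+$ propagates this inequality up to time $\tau_1$. For small $\eta$, Lemma \ref{l:profile} and \eqref{e:identities} then give
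\begin{equation}\label{e:layer}
\alpha>-1,\quad\mu>0,\quad z_\tau<0\quad\text{in }\KK',\qquad w_\tau<0\quad\text{in }\KK'\cap\{\tau=\tau_1\}.
\end{equation}

\medskip\noindent\textbf{A maximum principle.} Let $\Omega$ be the closure of the complement of $\KK$ or of $\KK'$. Let $(A,B)$ solve \eqref{e:linearized} and be constant for large $\tau$. Assume that $A,B\ge0$ on the axis, that $A\ge0$ where the $E_+$ curves enter $\Omega$, and that $B\ge0$ where the $E_-$ curves enter $\Omega$. We claim that $A,B\ge0$ in $\Omega$.

Near the axis, $\alpha,\beta,\mu=O(x)$ and $m\approx x^3$. So for large $C$, the function $\Psi=\exp(Cm^{1/3})$ satisfies $E_\pm\Psi>(|\alpha|+|\beta|+|\mu|)\Psi$ in $\Omega$, off the axis. For $\epsilon>0$, the pair $(A+\epsilon\Psi,B+\epsilon\Psi)$ is then a strict supersolution of the cooperative system \eqref{e:linearized}. At the smallest $m$ where one component vanishes, its derivative along its own characteristic would be positive, which is absurd. Letting $\epsilon\to0$ proves the claim.

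\medskip\noindent\textbf{Lower bounds.} We first apply the claim to $(-w_\tau,-z_\tau)$ outside $\KK'$. The hypotheses hold on the axis by \eqref{e:c0}, and on the boundary of $\KK'$ by \eqref{e:layer}. At $\tau=0$ and $x\ge1+\eta$, condition \eqref{e:bc} gives $-xw_\tau=uc(7-\mu)/4\ge0$. So $w_\tau,z_\tau\le0$ outside $\KK'$. There we have
\[ (c^3ux^2)_x=-x^2(c^3)_\tau\ge0 .\]
With \eqref{e:layer}, this gives $u\ge0$ everywhere and $u(0,\cdot)>0$. Since $0\le\mu<\sqrt3$, the formula for $w_\tau$ in \eqref{e:identities} now gives $\alpha>-1$ outside $\KK'$.

Next we apply the claim to $(Xw,Xz)$ outside $\KK$. The hypotheses follow from Lemma \ref{l:profile}, \eqref{e:c0} and \eqref{e:bc2}, because $1-\nu<1/4$ and $r-1<1/3$. So $Xz\ge0$, and \eqref{e:betalow} gives $\beta\ge-1/3$.
\end{proof}

\subsection{Convergence to a constant state}

\begin{proof}[Proof of Proposition \ref{p:euler}]
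By Lemma \ref{l:global}, there is $x_1$ such that, for $x\ge x_1$, both $w$ and $z$ are nonincreasing in $\tau$ and eventually equal to $3c_\infty$. Hence
\begin{equation}\label{e:sandwich}
3c_\infty\le z\le w\le w(0,x)\le w(0,x_1)\qquad\text{for }x\ge x_1 .
\end{equation}
We claim that $w(0,x)\to3c_\infty$ as $x\to\infty$. By \eqref{e:bc} and \eqref{e:sandwich}, $\int^\infty u(0,x)\dd x/x<\infty$. Therefore $\int_{x_1}^Ru(0,x)\dd x=o(R)$. Let $\mathcal B=\frac12u^2+\frac32c^2$, so that $u_\tau+\mathcal B_x=0$. For any $\epsilon>0$, we integrate over $[0,\epsilon R]\times[x_1,R]$ and use $u\ge0$ to get
\[ \int_0^{\epsilon R}\big(\mathcal B(\tau,R)-\mathcal B(\tau,x_1)\big)\dd\tau\le o(R).\]
We have $\mathcal B(\tau,x_1)=\frac32c_\infty^2$ for large $\tau$, and $|\mathcal B_\tau|\le C/x$ by \eqref{e:identities}. So $\limsup_{R\to\infty}\mathcal B(0,R)\le\frac32c_\infty^2+C\epsilon$. Since $c\ge c_\infty$ and $\epsilon$ is arbitrary, the claim follows.

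By \eqref{e:sandwich}, $(u,c)\to(0,c_\infty)$ as $x\to\infty$, uniformly in $\tau$. On bounded ranges of $x$, the solution is eventually constant. So it converges uniformly to $(0,c_\infty)$ as $\tau\to\infty$. The scaling $\lambda^{r-1}(u,c)(\lambda^r\tau,\lambda x)$ fixes the self-similar solution, and we use it to make $c_\infty=\sqrt{5/3}$. Then (1) and (3) hold for large $T$.

To obtain (2), we multiply $(u,c-c_\infty)$ at $\tau=T$ by a cutoff that goes from $1$ to $0$ on $[R,2R]$. In $x\ge R/4$, the new data is bounded, has $c\ge c_\infty$, and has first derivatives $O(1/R)$. After rescaling both variables by $R$, the local theory for \eqref{e:riemann} gives a smooth solution in $x\ge R/2$ for a time comparable to $R$. For large $R$, it exists on $0\le\tau\le T$ and agrees with the original one near $x=R/2$. We glue the two there.
\end{proof}

\section{Estimates near the imploding Maxwellian}\label{s:estimates}

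Let $\gamma>\sqrt3$. Since $1-\nu\to1/(3+\sqrt3)$ as $r\to3-\sqrt3$, we can fix $r$ with
\[ \delta_0:=(3+\gamma)(1-\nu)-1>0 .\]
We fix a solution given by Proposition \ref{p:euler}, and regard it as a solution on a torus $\T=\T^3_{L_1}$. We study
\begin{equation}\label{e:scaled}
Df=\eps^{-1}Q(f,f),\qquad D:=\partial_t+v\cdot\nabla_x,\qquad (t,x)\in[-T,0)\times\T .
\end{equation}
Constants may depend on the kernel, on the Euler solution and on the number $k$ of derivatives. They never depend on $\eps$ or $t$.

\subsection{The linearized Euler equations}

Let
\[ \vartheta=\sqrt{3/5}\,c,\qquad\xi=\frac{v-\bu}\vartheta,\qquad\MM=M(\xi),\qquad\psi=(\psi_0,\dots,\psi_4)=\Big(\frac{|\xi|^2}{\sqrt{15}},\ \xi,\ \frac{|\xi|^2-5}{\sqrt{10}}\Big).\]
The function $\MM$ is the local Maxwellian with density $\vartheta^3$, velocity $\bu$ and temperature $\vartheta^2$. By \eqref{e:euler}, $D\MM$ is microscopic and
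\begin{equation}\label{e:Dxi}
D\xi=5\nabla\vartheta-\xi\cdot\nabla\bu+\big(\tfrac13\dv\bu-\xi\cdot\nabla\vartheta\big)\xi .
\end{equation}
The $\psi_i$ are orthonormal for $M(\xi)\dd\xi$. For $a(t,x)\in\R^5$, we set $\Pi a=\MM\,\psi\cdot a$ and
\[ \LL a:=\int\psi\,D(\Pi a)\dd\xi=\PP a+\mathsf Ba,\qquad\PP=\partial_t+\bu\cdot\nabla+c\sum_{j=1}^3A_j\partial_j .\]
Here $A_j=e_0\otimes e_j+e_j\otimes e_0$, and the matrix $\mathsf B$ is linear in $(\nabla\bu,\nabla c)$. For a scalar function $\omega$, we regard $\PP\omega$ as a symmetric matrix.

Let $d^2$ be a smooth function on $\T$ that equals $|x|^2$ near the origin and is positive elsewhere. For a small $\lambda>0$, chosen in Lemma \ref{l:top}, we define
\[ \varrho=(\tau^{2\nu}+d^2)^{r/2},\qquad\zeta=\tau+\lambda\varrho,\qquad\ell=\zeta^\nu,\qquad\mathrm d\mathfrak m=\ell^{-3}\dd x,\qquad\{a\}_j^2=\sum_{i\le j}\ell^{2i}|\nabla^ia|^2 .\]
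The functions $\zeta$ and $\ell$ are the local time and length scales of the flow. Indeed, by \eqref{e:decay},
\begin{equation}\label{e:symbol}
c\approx\ell/\zeta,\qquad|\nabla^j(\bu,c)|\lesssim\ell^{1-j}/\zeta,\qquad|\nabla\zeta|\lesssim\zeta/\ell,\qquad|\zeta_t|\lesssim1 .
\end{equation}
Also, $|\PP\varrho|+\varrho(|\nabla\bu|+|\nabla c|)\le C_1$, with $C_1$ independent of $\lambda$.

The first lemma says that high derivatives are damped. This use of \eqref{e:repulsive} goes back to \cite{MRRS}, and to \cite{CGSS} in the non-radial case. Let
\[ \mathcal F_k(a)=\nabla^ka\cdot(\PP\ell^{2k})\nabla^ka+2\ell^{2k}\,\nabla^ka\cdot[\LL,\nabla^k]a .\]

\begin{lemma}\label{l:top}
There are $\lambda,\eta_0>0$ such that, for all $k\ge1$ and $N\in\R$,
\[ \int\zeta^{-N}\mathcal F_k(a)\dm\le\int\zeta^{-N-1}\Big(-\eta_0k\{a\}_k^2+C_{k,N}\{a\}_{k-1}^2+C_{k,N}\,\zeta\{a\}_k^2\Big)\dm .\]
\end{lemma}

\begin{proof}
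Terms bounded by $C\zeta^{-1}\{a\}_k\{a\}_{k-1}$ are acceptable, by Young's inequality. Up to such terms, the commutator part of $\mathcal F_k$ is
\[ -2k\ell^{2k}\sum_b\sum_{i,j}\partial_ib\cdot(\partial_i\bu_j+\partial_ic\,A_j)\partial_jb,\]
where $b$ runs over the components of the tensor $\nabla^{k-1}a$. We have $\partial_ib\cdot A_j\partial_jb=\partial_ib_0\,\partial_jb_j+\partial_jb_0\,\partial_ib_j$. The difference of these two products is $\partial_i(b_0\partial_jb_j)-\partial_j(b_0\partial_ib_j)$, which is acceptable after an integration by parts. Moreover, $|2\sum_{i,j}\partial_ic\,\partial_jb_0\,\partial_ib_j|\le|\nabla c||\nabla b|^2$.

So the commutator contributes at most $2k\,\Sigma\,\ell^{2k}|\nabla^ka|^2$, where $\Sigma$ is $|\nabla c|$ plus the largest eigenvalue of the symmetric matrix $-\nabla\bu$. Near $(0,0)$, \eqref{e:repulsive} gives $\zeta\Sigma\le\nu-\eta_1+C_1\lambda$ for some $\eta_1>0$. Elsewhere, $\Sigma$ is bounded. On the other hand, $\PP\ell^{2k}\le-2k\nu(1-C_1\lambda)\ell^{2k}/\zeta$. We conclude by taking $\lambda$ small.
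\end{proof}

\begin{lemma}\label{l:linear}
Let $I\subset(0,\infty)$ be a bounded open interval. For every large $n$, there are $N\in I$, a finite-dimensional space $V\subset C^\infty(\T;\R^5)$, and a linear map $H\mapsto\mathcal TH\in V$, with the following property. Whenever the right-hand side below is finite, the solution of $\LL a=H$ with $a(-T)=\mathcal TH$ satisfies
\begin{equation}\label{e:linear}
\sup_{t}\int\zeta^{-N}\{a\}_n^2\dm+\int_{-T}^0\!\int\zeta^{-N-1}\{a\}_n^2\dm\dd t\le C\int_{-T}^0\!\int\zeta^{1-N}\{H\}_n^2\dm\dd t .
\end{equation}
\end{lemma}

\begin{proof}
Let $N_1=1+\sup I$, and let $0\le N\le N_1$. For any weight $\omega$,
\[ \frac d{dt}\int\omega|b|^2\dd x\le\int\Big(b\cdot(\PP\omega)b+2\omega\,b\cdot\LL b+\frac C\zeta\omega|b|^2\Big)\dd x .\]
We use this twice. First we take $b=\nabla^na$ and $\omega=\zeta^{-N}\ell^{2n-3}$. By Lemma \ref{l:top}, for large $n$ this gives a damping term, with an error involving $\{a\}_{n-1}$. By interpolation (integration by parts), we may replace $\{a\}_{n-1}$ by $|a|$ in this error.

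Next we take $b=a$ and $\omega=e^{K\tau/\zeta}\zeta^{-N}\ell^{-3}$. Note that
\[ \PP(\tau/\zeta)=-\lambda\zeta^{-2}(\varrho+\tau\PP\varrho)\le-\lambda\zeta^{-2}(\varrho-C_1\tau).\]
So for large $K$ we get a damping term in the region $\varrho\ge2C_1\tau$. Fix $R$ large and then $\tau_*$ small, so that the flow is self-similar in $\mathcal C=\{|x|\le R\tau^\nu,\ \tau\le\tau_*\}$. We add a large multiple of the second inequality to the first, and treat the terms with bounded coefficients by Gr\"onwall's lemma. On any interval $[t_0,t_1]$, the left-hand side of \eqref{e:linear} is then bounded by a constant times
\begin{equation}\label{e:compact}
\int\zeta^{-N}\{a\}_n^2\dm\Big|_{t_0}+\iint\zeta^{1-N}\{H\}_n^2\dm\dd t+\iint_{\mathcal C}\zeta^{-N-1}|a|^2\dm\dd t,
\end{equation}
with the time integrals taken over $[t_0,t_1]$. It remains to control the last term.

In the variables $x/\tau^\nu\in B_R$ and $\sigma=\log(\tau_*/\tau)$, the operator $\tau\LL$ is symmetric hyperbolic and independent of $\sigma$. For large $R$, all its characteristics exit through $\partial B_R$. So it generates a strongly continuous semigroup $S(\sigma)$ on $H^n(B_R)$ and on $L^2(B_R)$, with no boundary condition. We extend $b\in H^n(B_R)$ to $\T$, and apply \eqref{e:compact} with $t_0=-\tau_*$, $H=0$ and $N=N_1$. This gives
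\[ \|S(\sigma)b\|_{H^n}\le Ce^{-N_1\sigma/2}\|b\|_{H^n}+C(\sigma)\|b\|_{L^2}.\]
The embedding $H^n\subset L^2$ is compact, so the essential norm of $S(\sigma)$ is at most $Ce^{-N_1\sigma/2}$. By the theory of quasi-compact semigroups \cite[Section V.3]{EN}, for all but finitely many $N\in I$, the semigroup $e^{N\sigma/2}S(\sigma)$ has an exponential dichotomy whose unstable projection $P_u$ has finite rank. Fix such an $N$. By Duhamel's formula and Young's convolution inequality, the last term in \eqref{e:compact} is bounded by $C\|a(-\tau_*)\|_{H^n}^2$ plus the right-hand side of \eqref{e:linear}, provided that
\begin{equation}\label{e:LP}
P_u\,a(-\tau_*)=-\int_0^\infty S(-\sigma)P_u(\tau H)\dd\sigma .
\end{equation}

The equation $\LL a=0$ can be solved backward on $[-T,-\tau_*]\times\T$, and smooth functions are dense in $H^n(B_R)$. So for this equation, the map $a(-T)\mapsto P_ua(-\tau_*)$ sends $C^\infty(\T)$ onto the range of $P_u$. Choose a subspace $V$ on which it is a bijection. For each $H$, there is then a unique $a(-T)=\mathcal TH\in V$ for which \eqref{e:LP} holds. It depends linearly and boundedly on $H$.
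\end{proof}

\subsection{A weight between Gaussian and polynomial}\label{s:weight}

Here we consider functions of the velocity only. Let $q=p_0(\|M\|_6+2)$, as in Lemma \ref{l:poly}. For $q\le p\le q+k+1$ and small $\kappa>0$, we define
\[ W_p=\frac1{M+\kappa^2\vv^{-2p}},\qquad\langle g,h\rangle_p=\int W_p\,gh\dd v,\qquad|h|_p=\langle h,h\rangle_p^{1/2},\qquad[h]_p=\|W_p^{1/2}h\|_{0,*}.\]
Let $\Lambda=\log(1/\kappa)$. We write $A\lessapprox B$ when $A\le C\Lambda^CB$.

Set $\chi=MW_p\in(0,1)$. Considering separately the regions $|v|^2\le16\Lambda$ and $|v|^2>16\Lambda$, we see that $\vv^n\chi\lesssim\Lambda^{n/2}$ for each $n$. By direct computation,
\begin{equation}\label{e:W}
\begin{gathered}
1-\chi\le\kappa M^{-1/2},\qquad|\nabla\chi|\lesssim\vv\chi(1-\chi),\qquad|\nabla\log W_p|\lesssim\vv\chi+\vv^{-1}\lesssim\Lambda\vv^{-1},\\
\vv^{2p}\lesssim W_p\le M^{-1},\qquad W_q\le W_p\le\vv^{2(p-q)}W_q .
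\end{gathered}
\end{equation}
In particular, $\|h\|_{p,*}\lessapprox[h]_p\lessapprox[h]_{p'}$ for $p\le p'$. Also, $[h]_p\lessapprox1$ if $h$ is $M$ times a fixed polynomial.

We split $h=h^\flat+h^\sharp$, with $h^\flat=\chi h$ and $h^\sharp=(1-\chi)h$. The reason for our choice of weight is the identity
\begin{equation}\label{e:key}
W_ph=M^{-1}h^\flat=\kappa^{-2}\vv^{2p}h^\sharp .
\end{equation}
It lets us read each product $\langle\cdot,h\rangle_p$ as a Gaussian product or as a polynomial one, whichever is convenient. Note that
\[ M^{-1/2}h^\flat=\chi^{1/2}W_p^{1/2}h,\qquad\kappa^{-1}\vv^ph^\sharp=(1-\chi)^{1/2}W_p^{1/2}h .\]
The functions $\vv^n\chi^{1/2}$ and $(1-\chi)^{1/2}$ have Lipschitz norm $\lessapprox1$. With Proposition \ref{p:GS}, this gives
\begin{equation}\label{e:split}
\|h^\flat\|_G+\kappa^{-1}\|h^\sharp\|_6\lessapprox|h|_q,\qquad[h]_p\lessapprox\|h^\flat\|_{G,*}+\kappa^{-1}\|h^\sharp\|_{p,*}\lessapprox[h]_p .
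\end{equation}

\begin{lemma}\label{l:hybrid}
Let $q\le p\le q+k$ and let $\kappa$ be small. Then, with $\psi_i=\psi_i(v)$,
\begin{align}
|\langle Q(g,h),\phi\rangle_p|&\lessapprox\big(|g|_q[h]_{p+1}+[g]_p|h|_q\big)[\phi]_p,\label{e:H1}\\
|\langle Q(g,h),M\psi_i\rangle_p|&\lessapprox\kappa\,|g|_q|h|_q .\label{e:H2}
\end{align}
If $F=M+\varphi\ge0$, $|\varphi|_q\le\kappa^{1/10}$, and $h$ is microscopic, then
\begin{equation}\label{e:H3}
\langle Q(F,h)+Q(h,M),h\rangle_p\le-\Lambda^{-C}[h]_p^2+\Lambda^C[\varphi]_p^2|h|_q^2 .
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{e:H1}, we split $g$ and $\phi$ with the index $p$, and $h$ with the index $p+1$. By \eqref{e:key},
\[ \langle Q(g,h),\phi\rangle_p=\int Q(g^\flat,h^\flat)\frac{\phi^\flat}M\dd v+\kappa^{-2}\big(Q(g^\sharp,h)+Q(g^\flat,h^\sharp),\phi^\sharp\big)_p .\]
We conclude with Proposition \ref{p:GS}, \eqref{e:P1} and \eqref{e:split}.

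Since $\psi_i$ is a collision invariant, the product in \eqref{e:H2} equals $-\int Bg_*h(\Phi'-\Phi)$, with $\Phi=(1-\chi)\psi_i$. Let $e(v)=\min(\kappa^{-1},\exp(|v|^2/4))$. By \eqref{e:W}, $|\nabla\Phi|\lesssim\kappa\vv^3e$. The segment $[v,v']$ lies in the ball of radius $(|v|^2+|v_*|^2)^{1/2}$, so
\[ B|\Phi'-\Phi|\lesssim\kappa\,\theta\,b(\cos\theta)\,\vv^6e(v)\,\langle v_*\rangle^6e(v_*).\]
The function $\theta b$ is integrable because $s<1/2$. Since $q\ge8$, we have $\|\vv^6eW_q^{-1/2}\|_{L^2}\lessapprox1$. Cauchy--Schwarz gives \eqref{e:H2}.

For \eqref{e:H3}, let $Y=\|h^\flat\|_{G,*}+\kappa^{-1}\|h^\sharp\|_{p,*}$ and write
\[ Q(F,h)+Q(h,M)=\big[Q(M,h^\flat)+Q(h^\flat,M)\big]+\big[Q(F,h^\sharp)+Q(h^\sharp,M)\big]+Q(\varphi,h^\flat).\]
We test the first bracket with $h^\flat/M$. Since $h$ is microscopic, $\|Ph^\flat\|_{G,*}\lesssim\|h^\sharp\|_6\le\kappa Y$. So this term is at most $-c\|h^\flat\|_{G,*}^2+C\kappa^2Y^2$.

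We test the second bracket with $\kappa^{-2}\vv^{2p}h^\sharp$. By \eqref{e:P2}, this gives at most
\[ \kappa^{-2}\big(-c\|h^\sharp\|_{p,*}^2+C\|h^\sharp\|_p^2+C\|\varphi\|_{p,*}^2\|h^\sharp\|_6^2\big).\]
Using \eqref{e:key} on the ball $B_R$, we have $\|h^\sharp\|_p^2\le R^{-\gamma}\|h^\sharp\|_{p,*}^2+C_R\kappa^4\|h^\flat\|_G^2$. So the middle term is absorbed when $R$ is large and $\kappa$ is small.

Finally, we split $\varphi$ as in the proof of \eqref{e:H1}. The extra weight costs nothing here, because $\|h^\flat\|_{p+1,*}\lesssim\|h^\flat\|_{G,*}$. We obtain $|\langle Q(\varphi,h^\flat),h\rangle_p|\lessapprox|\varphi|_qY^2+[\varphi]_p|h|_qY$. Adding the three bounds and using \eqref{e:split} gives \eqref{e:H3}.
\end{proof}

\subsection{The energy inequality}

From now on,
\[ \kappa(t,x)=\eps\zeta^{\delta_0}.\]
At each $(t,x)$, the norms of Section \ref{s:weight} are taken in the variable $\xi$, with this value of $\kappa$. The symbol $\nabla$ always denotes the $x$-gradient at fixed $v$, so it commutes with $D$ and preserves microscopic functions. Writing $\eps^{-1}Q$ in the variable $\xi$ produces the factor $\vartheta^{3+\gamma}/\eps\approx1/(\kappa\zeta)$. Since $\kappa\lesssim\eps$, any positive power of $\kappa$ times any power of $\Lambda$ is $o(1)$, uniformly as $\eps\to0$.

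Let $f$ be a smooth solution of \eqref{e:scaled}. We decompose it as
\[ f=\MM+\varphi,\qquad\varphi=\Pi a+g,\qquad a=\int\psi\,\varphi\dd\xi,\]
so that $g$ is microscopic. The conservation laws become
\begin{equation}\label{e:a}
\LL a=H:=-\vartheta\int\psi\,\xi\cdot\nabla g\dd\xi .
\end{equation}
To avoid losing a derivative, we estimate the fluid and microscopic parts together, as in \cite{JSWZZ}. For $0\le j\le k$, let
\[ Z_j=\Pi\nabla^ja+\nabla^jg,\qquad q_j=q+k-j,\qquad b_j=\frac14+\frac{k-j}{4k},\qquad\iota=\frac1{8k},\]
\[ g_j=\ell^j[\nabla^jg]_{q_j},\qquad G_j=\sum_{i\le j}g_i,\qquad e_j=\{a\}_j+\sum_{i\le j}\ell^i|\nabla^ig|_q,\]
and $G_{-1}=0$. Since $\nabla^ja=\int\psi Z_j\dd\xi$, we have $|Z_j|_{q_j}\approx|\nabla^ja|+|\nabla^jg|_{q_j}$. By \eqref{e:symbol},
\begin{equation}\label{e:Hbound}
\{H\}_{j-1}\lesssim G_j/\zeta .
\end{equation}
The energy, the dissipation and the lower order term are
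\begin{gather*}
\EE=\sum_{j\le k}\int\kappa^{-b_j}\ell^{2j}|Z_j|_{q_j}^2\dm,\qquad\DD=\int\Big(\kappa^{-1/4}\{a\}_k^2+\sum_{j\le k}\kappa^{\iota-1-b_j}g_j^2\Big)\frac{\dm}\zeta,\\
\mathcal N=\int\kappa^{-1/2}\{a\}_{k-1}^2\frac{\dm}\zeta .
\end{gather*}

\begin{lemma}\label{l:sobolev}
At every point, $e_{k-2}^2\lessapprox\kappa^{1/4}\EE$, and $\ell^{2i}[\nabla^ig]_{q_3}^2\lessapprox\zeta\kappa^{5/4-\iota}\DD$ for $i=0,1$. In particular, if $\EE\le3$ and $\eps$ is small, then $|\varphi|_q\le\kappa^{1/10}$.
\end{lemma}

\begin{proof}
We have $|\nabla\xi|\lesssim\xx/\ell$, so \eqref{e:W} gives $|\nabla_x\log W_p|\lesssim\Lambda/\ell$. Thus the weights at any two points of a ball of radius $\ell/\Lambda$ are comparable, and their ratio has Lipschitz norm $\lessapprox1$ in $\xi$. The velocity norms at these points are therefore equivalent up to powers of $\Lambda$. We freeze the norm at the center, and apply the embedding $H^2\subset L^\infty$ on this ball to functions with values in that Hilbert space.
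\end{proof}

\begin{prop}\label{p:energy}
Let $k$ be large, and let $b>1$ and $C_2>0$. If $\eps$ is small enough, then at any time when $\EE\le3$ and $\{a\}_{k-3}^2\le C_2\kappa^b$ on $\T$,
\[ \EE'+\DD\le C(\EE+\mathcal N)+C\int\kappa^{1/4}\frac{\dm}\zeta .\]
\end{prop}

\begin{proof}
Let $\mathcal Ra=D\Pi a-\Pi\LL a$. This function is microscopic, and it involves only $a$ and $\nabla a$, since the time derivatives cancel. We have $Dg=\eps^{-1}Q(f,f)-D\MM-\Pi H-\mathcal Ra$. Hence
\begin{equation}\label{e:Z}
DZ_j=\eps^{-1}\nabla^jQ(f,f)+\Pi[\LL,\nabla^j]a+[\Pi,\nabla^j]H+\big([\mathcal R,\nabla^j]a-\nabla^jD\MM\big).
\end{equation}
The $j$th term of $\EE$ is $\iint\omega_j|Z_j|^2\dd v\dd x$, with $\omega_j=\kappa^{-b_j}\ell^{2j-3}\vartheta^{-3}W_{q_j}$. Its derivative is
\[ \iint\big((D\omega_j)|Z_j|^2+2\omega_jZ_j\cdot DZ_j\big)\dd v\dd x .\]
We estimate the velocity integrals at a fixed $x$, leaving out the common factor $\kappa^{-b_j}\dm$.

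\medskip\noindent\textbf{Terms without $Q$.} We call a term \emph{negligible} if its size is
\[ \lessapprox\zeta^{-1}\big(1+\{a\}_j+G_j\big)\big(\kappa\{a\}_j+G_j\big).\]
For small $\eps$, such a term is at most $\zeta^{-1}\big(\kappa^{3/4}(1+\{a\}_j^2)+\kappa^{-7/8}G_j^2\big)$. Since $b_j\le1/2$, the negligible terms contribute at most $o(1)\DD+C\int\kappa^{1/4}\zeta^{-1}\dm$ in total.

After multiplication by $\ell^j\zeta$, each of the last three terms in \eqref{e:Z} is $\MM$ times a polynomial in $\xi$ of bounded degree. By \eqref{e:symbol} and \eqref{e:Hbound}, the coefficients are $O(\{a\}_j)$, $O(G_j)$ and $O(1+\{a\}_j)$, respectively. So their products with $\nabla^jg$ are negligible, and so is the whole contribution of $[\Pi,\nabla^j]H$. In the products with $\Pi\nabla^ja$, we may replace $W_{q_j}$ by $1/\MM$ with a negligible error, because $1-\chi\le\kappa\MM^{-1/2}$. The last term of \eqref{e:Z} then gives zero, since it is microscopic. The term $\Pi[\LL,\nabla^j]a$ gives $2\ell^{2j}\nabla^ja\cdot[\LL,\nabla^j]a$.

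By \eqref{e:Dxi}, \eqref{e:symbol} and \eqref{e:W}, we have $|D\log\omega_j|\lessapprox\xx/\zeta$. Since $\gamma\ge1$, the parts of $(D\omega_j)|Z_j|^2$ that contain $\nabla^jg$ are negligible. For the part that is quadratic in $\Pi\nabla^ja$, we use instead
\[ |D\log(\ell^{-2j}\omega_j)|\lesssim\xx^3/\zeta .\]
When $j=k$, the constant here does not depend on $k$, because $q_k=q$ and $b_k=1/4$. The derivative of the factor $\ell^{2j}$ gives $\nabla^ja\cdot(\PP\ell^{2j})\nabla^ja$, up to a negligible error.

For $j<k$, the terms that are not negligible are thus bounded by $C\zeta^{-1}\{a\}_{k-1}^2$, and they contribute $C\mathcal N$. For $j=k$, they are bounded by $\mathcal F_k(a)+C_0\zeta^{-1}\{a\}_k^2$, with $C_0$ independent of $k$. We require $\eta_0k\ge C_0+2$. By Lemma \ref{l:top}, their contribution is then at most
\begin{equation}\label{e:good1}
-2\int\kappa^{-1/4}\{a\}_k^2\frac{\dm}\zeta+C(\EE+\mathcal N).
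\end{equation}

\medskip\noindent\textbf{The collision term.} Since $Q(\MM,\MM)=0$ and $Q(\MM,\Pi a)+Q(\Pi a,\MM)=0$ identically,
\[ Q(f,f)=Q(f,g)+Q(g,\MM)+Q(\varphi,\Pi a).\]
We expand $\nabla^j$ of this expression by Leibniz's formula. We estimate all the products with $\Pi\nabla^ja$ by \eqref{e:H2}. In the products with $\nabla^jg$, we apply \eqref{e:H3} to $Q(f,\nabla^jg)+Q(\nabla^jg,\MM)$, and \eqref{e:H1} to the remaining terms. In those, a derivative $\nabla^ig$ in the second argument has $i<j$, so $q_j+1\le q_i$. After Young's inequality, we obtain
\begin{equation}\label{e:collision}
\eps^{-1}\ell^{2j}\langle\nabla^jQ(f,f),Z_j\rangle_{q_j}\le\frac1{\kappa\zeta}\Big(-\Lambda^{-C}g_j^2+\Lambda^C\big(G_{j-1}^2+\kappa^2\{a\}_j^2+\{a\}_{k-3}^2\{a\}_j^2+J_j^2\big)\Big),
\end{equation}
where
\[ J_j=\sum_{i\le j}e_{j-i}\,\ell^i[\nabla^ig]_{\min(q_i,\,q_j+1)} .\]
Here we used $\{a\}_i\{a\}_{j-i}\le\{a\}_{k-3}\{a\}_j$, which holds for $k\ge6$.

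We multiply \eqref{e:collision} by $\kappa^{-b_j}$ and integrate. The first term gives at most
\begin{equation}\label{e:good2}
-2\int\kappa^{\iota-1-b_j}g_j^2\frac{\dm}\zeta .
\end{equation}
The term $G_{j-1}^2$ gives $o(1)\DD$, because $b_i\ge b_j+2\iota$ for $i<j$. The next two give $o(1)(\DD+\mathcal N)$, because $b>1$.

It remains to treat $J_j$. If $j-i\le k-2$, the first bound of Lemma \ref{l:sobolev} shows that the square of the $i$th term is $\lessapprox\kappa^{1/4}g_i^2$. It contributes $o(1)\DD$. If $j-i\ge k-1$, then $i\le1$ and $q_j+1\le q_3$. By the second bound of Lemma \ref{l:sobolev}, the contribution is at most
\[ \DD\int\Lambda^C\kappa^{1/4-\iota}\kappa^{-b_j}e_j^2\dm\le o(1)\,\EE\DD .\]
The negative terms in \eqref{e:good1} and \eqref{e:good2} add up to $-2\DD$, which absorbs all the $o(1)\DD$ terms.
\end{proof}

\section{Existence of solutions that blow up}

\begin{proof}[Proof of Theorem \ref{t:main}]
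We use the Euler solution of Proposition \ref{p:euler}, with $\delta$ small compared to $\eps_0$. Fix $k$ so large that Proposition \ref{p:energy} applies, and that Lemma \ref{l:linear} applies with $n=k-1$ and $I=(\delta_0,9\delta_0/8)$. Write $N=b\delta_0$, so that $1<b<9/8$. Fix a norm on $V$, and let $\mathbb B=\{a_0\in V:\|a_0\|\le\eps^{1/2}\}$.

For $a_0\in\mathbb B$, let $f$ be the solution of \eqref{e:scaled} whose data at time $-T$ is the local Maxwellian with the same mass, momentum and energy densities as $\MM+\Pi a_0$. Then $a(-T)=a_0$. The function $\varphi(-T)$ and its $x$-derivatives are $O(\|a_0\|)$ in the norm $\|\cdot\|_G$, so $\EE(-T)\lesssim\eps^{1/2}$. Let
\[ \mathcal Y(t)=\sup_{[-T,t]}\EE+\int_{-T}^t\DD .\]
While $\mathcal Y\le3$, Lemma \ref{l:sobolev} gives
\begin{equation}\label{e:close}
\|\xx^q(f-\MM)\|_{L^2_\xi}\lesssim\kappa^{1/10}.
\end{equation}
Since $f\log f\le f^2$, this implies \eqref{e:hydro} as long as $t$ stays away from $0$. By Proposition \ref{p:local}, the solution cannot break down at a negative time unless $\mathcal Y$ has first exceeded $3$.

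Fix $t_1\in(-T,0)$. Let $\phi:[0,\infty)\to[0,1]$ be continuous, with $\phi=1$ on $[0,1]$ and $\phi=0$ on $[2,\infty)$. With $H$ as in \eqref{e:a}, let $\tilde H=\phi(\mathcal Y(t))H$ as long as $t\le t_1$ and $\mathcal Y(t)\le2$, and let $\tilde H=0$ afterward. By \eqref{e:Hbound}, and because $b\le5/4-\iota$,
\[ \iint\zeta\kappa^{-b}\{\tilde H\}_{k-1}^2\dm\dd t\lesssim\int_{\{\mathcal Y\le2\}}\DD\dd t\le2 .\]
Let $\tilde a$ solve $\LL\tilde a=\tilde H$ with $\tilde a(-T)=\mathcal T\tilde H$. Multiplying \eqref{e:linear} by $\eps^{-b}$, we get
\begin{equation}\label{e:low}
\sup_t\int\kappa^{-b}\{\tilde a\}_{k-1}^2\dm+\iint\kappa^{-b}\{\tilde a\}_{k-1}^2\frac{\dm}\zeta\dd t\le C,
\end{equation}
with $C$ independent of $\eps$, $t_1$ and $a_0$. In particular, $\|\mathcal T\tilde H\|\lesssim\eps^{b/2}$. So for small $\eps$, the map $a_0\mapsto\mathcal T\tilde H$ sends $\mathbb B$ into itself. It is continuous, by Proposition \ref{p:local} applied up to the first time when $t=t_1$ or $\mathcal Y=3$. By Brouwer's theorem, it has a fixed point.

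Consider the solution that corresponds to this fixed point, on the part of $[-T,t_1]$ where $\mathcal Y\le1$. There $\tilde H=H$, and so $a=\tilde a$. By \eqref{e:low} and Sobolev's inequality, $\{a\}_{k-3}^2\le C_2\kappa^b$. Also, $\int\mathcal N\dd t\lesssim\eps^{1/2}$. The set $\{\zeta\le h\}$ has space-time volume $O(h^{1+3\nu})$, so
\[ \iint\kappa^{1/4}\frac{\dm}\zeta\dd t=\eps^{1/4}\iint\zeta^{\delta_0/4-1-3\nu}\dd x\dd t\lesssim\eps^{1/4}.\]
Proposition \ref{p:energy} and Gr\"onwall's lemma give $\mathcal Y\le C\eps^{1/4}<1$. By continuity, this bound holds on all of $[-T,t_1]$.

The smallness required of $\eps$ does not depend on $t_1$. We let $t_1\to0$ and take a convergent subsequence of the fixed points. By Proposition \ref{p:local}, the solution corresponding to the limit satisfies $\mathcal Y\le C\eps^{1/4}$ at every negative time at which it exists. So it exists on $[-T,0)$ and satisfies \eqref{e:close}. At $x=0$ we have $\bu=0$, $\vartheta=\sqrt{3/5}\,\bar c(0)\tau^{\nu-1}$, and $\kappa\to0$ as $t\to0$. Therefore
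\[ \int f(t,0,v)\dd v=(1+o(1))\,\vartheta^3,\qquad\int|v|^2f(t,0,v)\dd v=(3+o(1))\,\vartheta^5\qquad\text{as }t\uparrow0 .\]

Given a large $L$, we take $\eps=L_1/L$. The function $f(\eps t-T,\eps x,v)$ solves \eqref{e:boltzmann} on $\T^3_L$, and it blows up as stated at $T_*=T/\eps$. Its initial data is a local Maxwellian whose density, velocity and temperature are within $C\delta+o(1)$ of $(1,0,1)$ as $\eps\to0$, where $C$ is universal. This gives \eqref{e:small}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main2}]
Take any $r$ from Theorem \ref{t:profile}, and the solution of Proposition \ref{p:euler} with $\delta$ small. Fix $t_1<0$ with $\vartheta(t_1,0)^3>2K$. On $[-T,t_1]$ the Euler solution is smooth. We repeat the argument of Section \ref{s:estimates} on this interval, with
\[ \zeta=\ell=1,\qquad\kappa=\eps,\qquad\mathrm d\mathfrak m=\vartheta^3\dd x,\qquad W_p=\big(\MM+\eps^2\vv^{-2p}\big)^{-1}.\]
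The polynomial part of the weight now involves $v$ rather than $\xi$. Since $(\bu,\vartheta)$ ranges over a compact set, Section \ref{s:weight} is unchanged, except that Lemma \ref{l:poly} is applied in the variable $v$, with $q$ depending on that set.

The condition $\gamma\ge1$ was used in Proposition \ref{p:energy} only to control $D\omega_j$. Now $\omega_j=\eps^{-b_j}W_{q_j}$ and $D\vv=0$, so $|D\log\omega_j|\lesssim\xx^3\chi\lessapprox1$, and $\gamma>0$ suffices. Lemma \ref{l:top} is not needed, because the terms that it treats, and the fluid part of $\DD$, are now $O(\EE)$. Estimate \eqref{e:linear} holds on $[-T,t_1]$ with $V=\{0\}$, as the standard energy estimate for a symmetric hyperbolic system.

The previous proof, with $a_0=0$ and $b=9/8$, shows that for small $\eps$ the solution with data $\MM(-T)$ exists on $[-T,t_1]$ and satisfies \eqref{e:close}. Its mass density at $(t_1,0)$ is then larger than $K$. We rescale as before.
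\end{proof}

\end{document}
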